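# The optimal energy bound for Willmore minimizers under fixed conformal class in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract:** A closed Riemann surface has a smooth Willmore minimizer among its conformal immersions into $\mathbb R^3$ whenever the infimum of the energy is below $12\pi$. We prove that this constant is optimal, already for tori. On the hexagonal torus the infimum equals $12\pi$ and is not attained, and on all nearby tori it is larger. The constant is also optimal in every sufficiently large genus.

## 1 Introduction

Let $f:\Sigma\to\mathbb R^3$ be an immersion of a closed surface, with induced metric $g$ and mean curvature vector $\vec H$. Its Willmore energy
$$\mathcal W(f)=\frac14\int_\Sigma|\vec H|^2\,d\mu_g$$
is Möbius invariant, and it is at least $4\pi k$ if $f$ has a point of multiplicity $k$, see [LY]. For a closed Riemann surface $\Sigma$ we put
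$$\mathcal M(\Sigma):=\inf\{\mathcal W(f)\mid f:\Sigma\to\mathbb R^3\text{ smooth conformal immersion}\}.$$

Kuwert and Schätzle [KS] proved that this infimum is attained if it lies below a bound $\mathcal W_{3,p}\le 8\pi$ depending on the genus $p$. Kuwert and Li [KL] and Rivière [Ri] replaced the bound by $8\pi$, and Lamm and Schätzle [LS] included the value $8\pi$ for tori. Heller and Pedit [HP] point out that existence is open for tori far from the rectangular classes. They conjecture an equivariant minimizer in every class, and they mention evidence that $\mathcal M\le12\pi$ for all tori.

We determine the best constant.

**Theorem 6.2.** *Let $\Sigma$ be a closed Riemann surface of genus $p\ge1$.*

*(a) If $\mathcal M(\Sigma)<12\pi$, then the infimum is attained by a smooth conformal immersion. It satisfies $\Delta_g\vec H+Q(A^0)\vec H=g^{ik}g^{jl}A^0_{ij}q_{kl}$ with a transverse traceless tensor $q$.*

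*(b) If $\Sigma=\mathbb C/(\mathbb Z+e^{i\pi/3}\mathbb Z)$ is the hexagonal torus, then $\mathcal M(\Sigma)=12\pi$, and every conformal immersion has $\mathcal W>12\pi$.*

*(c) Every other torus sufficiently close to the hexagonal one has $\mathcal M>12\pi$.*

*(d) Every sufficiently large genus contains a surface with the two properties in (b).*

Parts (b) and (c) disprove both expectations from [HP]. It matters that the infimum is taken over immersions. If arbitrary branch points are admitted, a minimizer always exists [KL], [Ri], and on a torus its energy is at most $8\pi$. That is a different problem, because in $\mathbb R^3$ a branched double cover is not a limit of conformal immersions.

The main work is the lower bound in (b). To a torus we attach a renormalized Dirac determinant. It is nonnegative at real Floquet multipliers, grows with exponent $\mathcal W/2\pi$, and its Taylor series at the spin structure starts with the square of a quadratic form. A residue formula turns the growth into linear inequalities. For the trivial spin structure these are sharp. For the other spin structures, which include all embedded tori, four explicit linear combinations give a contradiction. All data needed to repeat this calculation are listed.

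The spectral curve of a torus goes back to Taimanov [Ta] and to Grinevich and Schmidt [GS], and Schmidt [Sc] proposed minimizing the Willmore energy through it. Our comparison curve is one of Krichever's elliptic soliton curves [Kr]. Combining residues with signs at real points is an idea of Petrovsky [Pe]. The regularization of branched covers follows [LS], and Marque [Ma] found the level $12\pi$ in the compactness theory of Willmore tori.

We do not decide whether the hexagonal torus is the only torus without a minimizer, nor whether $12\pi$ is optimal in the finitely many remaining genera.

## 2 Direct method

In a conformal coordinate, an immersion has the frame $(f_x/|f_x|,f_y/|f_y|,\nu)\in SO(3)$. On a torus $\mathbb C/\Gamma$ the frame induces a homomorphism $\Gamma\to\pi_1SO(3)=\mathbb Z_2$, which is unchanged by Möbius transformations. We call it the *spin structure*, and call it *trivial* if it vanishes.

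**Proposition 2.1.** *Let $\Sigma_m\to\Sigma$ in moduli space, and let $f_m$ be conformal immersions of $\Sigma_m$ with $\mathcal W(f_m)\to W_0<\infty$. After Möbius transformations, a subsequence converges weakly in $W^{2,2}$, away from finitely many points, to a branched conformal immersion $f$ of $\Sigma$ with $\mathcal W(f)\le W_0$. On tori the spin structure passes to the limit. Moreover:*

*(i) All multiplicities of $f$ are odd. If $f$ has a branch point, then $\mathcal W(f)\ge12\pi$. In case of equality, the inversion at that point is a branched minimal surface with a single end, of multiplicity three.*

*(ii) If $f$ has no branch point, then $\mathcal W(f)\ge\mathcal M(\Sigma)$. In case of equality, $f$ is smooth and satisfies the equation in Theorem 6.2 (a).*

**Proof:** The convergence is proved in [KL, §§3–4]. It is also shown there that rescalings of $f$ at a point of multiplicity $k$ converge to $z^k$, and that inversion at an image point lowers the energy by $4\pi$ times the total multiplicity. Part (ii) is [KS, Proposition 5.2 and Theorem 7.4], where no energy bound is assumed.

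In any family of parallel closed curves avoiding the exceptional points, Fubini's theorem gives one curve on which a subsequence of $Df_m$ converges uniformly. Hence the homotopy class of the frame passes to the limit. On a small circle the frame of $f_m$ is contractible, as it extends over the disc. The frame of $z^k$ represents $k-1$ modulo $2$. So $k$ is odd, and (i) follows. ///

**Proposition 2.2.** *If $\phi:\Sigma\to\mathbb C\cup\{\infty\}$ is holomorphic of degree three and all its branch points have multiplicity three, then $\mathcal M(\Sigma)\le12\pi$.*

**Proof:** We may assume that the poles are simple, and we regard $\mathbb C$ as a plane in $\mathbb R^3$. Near a branch point write $\phi=\phi_0+z^3/3$, and replace $\phi$ by
$$(\phi-\delta^2\eta\bar z,\ \delta\eta\operatorname{Re}z^2)$$
with a fixed cutoff function $\eta$. Where $\eta=1$, this is a conformally immersed Enneper surface. Elsewhere it tends smoothly to $\phi$ as $\delta\to0$. So the conformal structure tends to that of $\Sigma$, and $\int|\vec H|^2\to0$.

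To correct the conformal class, choose regular points $x_1,\dots,x_n$ at which evaluation of holomorphic quadratic differentials is an isomorphism onto $\mathbb C^n$. Near $x_j$ use the coordinate $\zeta=\phi-\phi(x_j)$ and add the height function
$$|t_j|^{1/2}\chi(e^{-i\arg(t_j)/2}\zeta),\qquad t_j\in\mathbb C.$$
Here $\chi$ is even, has small support, and satisfies $\int(\chi_{\bar\zeta})^2=1$. The Beltrami coefficient is the square of the $\bar\zeta$-derivative of the height, up to $O(|t|^2)$. Its pairing with a quadratic differential $q$ is therefore $\sum t_jq(x_j)$, up to a small multiple of $|t|$.

Hence the map from a small sphere $|t|=\varrho$ to Teichmüller space has nonzero degree about $\Sigma$. For $\delta$ small compared with $\varrho$, some $t$ with $|t|<\varrho$ gives exactly the class of $\Sigma$. An inversion closes the three flat ends and yields a smooth immersion with energy $12\pi+o(1)$ as $\varrho\to0$. ///

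The proposition applies to $\phi=\wp'$ on the hexagonal torus, where $\wp''=6\wp^2$.

## 3 The determinant

Let $T=\mathbb C/\Gamma$ have area $\pi$. Put $\epsilon=-1$ on $2\Gamma$ and $\epsilon=1$ on the rest of $\Gamma$. Multiplying the Weierstrass sigma function by a suitable factor $e^{-\beta a^2/2}$ gives a function $\sigma$ with
$$\sigma(a+\gamma)=-\epsilon(\gamma)e^{\bar\gamma a+|\gamma|^2/2}\sigma(a),\qquad\gamma\in\Gamma.$$
We write $\zeta=\sigma'/\sigma$ and $\bar\sigma(b)=\overline{\sigma(\bar b)}$. The hexagonal lattice is the one with $g_2=0$, and for it $\beta=0$.

For a conformal immersion of $T$, the Weierstrass representation [Ta] provides a smooth real function $U$ on $T$ and a nowhere vanishing solution of
$$\bar\partial\psi_1=U\psi_2,\qquad\partial\psi_2=-U\psi_1.$$
The pair $\psi$ changes sign under $\Gamma$ according to the spin structure, and
$$w:=\frac1\pi\int_TU^2=\frac{\mathcal W(f)}{4\pi}.$$
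The components of $f_z$ span $\psi_1^2,\bar\psi_2^2,\psi_1\bar\psi_2$. Therefore
$$\int_T\psi_1^2=\int_T\psi_2^2=\int_T\psi_1\bar\psi_2=0.\tag{3.1}$$

Solutions of the form $e^{a\bar z-bz}$ times a periodic function correspond to the kernel of
$$D_{a,b}=\begin{pmatrix}U&\partial-b\\-\bar\partial-a&U\end{pmatrix},\qquad(a,b)\in X:=\mathbb C^2/\{(\gamma,\bar\gamma)\mid\gamma\in\Gamma\}.$$
We call $(a,b)$ *real* if $a+\bar b\in\Gamma$, and we put $\xi=a-\bar b$. The spin structure corresponds to a *spin point* $(\gamma/2,\bar\gamma/2)$, which is the origin in the trivial case.

**Proposition 3.1.** *For each smooth real $U$ there is an even meromorphic function $\Phi$ on $X$ such that $F:=-\sigma(a)\bar\sigma(b)\Phi$ is entire, $F\not\equiv0$, and:*

*(i) $\Phi\ge0$ at real points.*

*(ii) $|\Phi|\le C_\delta(1+|\xi|)^{2w}$ if $\operatorname{dist}(\bar b,\Gamma)\ge\delta$ and $\operatorname{dist}(a,\Gamma)\ge\delta/(1+|\xi|)$.*

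*(iii) Locally, $F$ is a nonvanishing holomorphic function times the determinant of a finite-dimensional Schur complement of $D_{a,b}$.*

*For $U=0$ we have $\Phi=1$. The function $F$ belonging to $\tau U$ depends continuously on $\tau\in\mathbb R$.*

**Proof:** On the Fourier mode $e^{\gamma\bar z-\bar\gamma z}$, the operators $\bar\partial+a$ and $\partial-b$ act by $a+\gamma$ and $-(b+\bar\gamma)$. Let $U_\gamma$ be the Fourier coefficients of $U$, so that $w=\sum|U_\gamma|^2$. We put
$$B=(\bar\partial+a)^{-1}U(\partial-b)^{-1}U,\qquad\vartheta(a,b)=\sum_\gamma\Big(\frac1{(a+\gamma)(b+\bar\gamma)}-\frac1{1+|\gamma|^2}\Big),$$
$$\Phi=\det{}_2(1+B)\exp\Big(-\sum_\nu|U_\nu|^2\,\vartheta(a,b+\bar\nu)\Big).$$
The operator $B$ is Hilbert–Schmidt, and $\vartheta$ is well defined on $X$.

Truncate $D_{a,b}$ to the modes in a disc of radius $R$ with any fixed centre. Divide its determinant by the one for $U=0$, and multiply by $\exp(w\sum_{|\gamma|\le R}(1+|\gamma|^2)^{-1})$. The result tends to $\Phi$ as $R\to\infty$. After finitely many modes are deleted, the operator is invertible near a given point, and the same limit is a nonvanishing holomorphic function. Schur's formula now shows that $F$ is entire and gives (iii). Transposition shows that $\Phi$ is even.

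At a real point, a twist of the map $j\psi=(-\bar\psi_2,\bar\psi_1)$ by a Fourier mode commutes with $D_{a,b}$. It preserves the truncation centred at $-(a+\bar b)/2$. A complex matrix commuting with a quaternionic structure has nonnegative determinant, which gives (i).

For (ii) let $a$ lie in the period cell around $0$. Under the stated conditions,
$$\|B\|_{HS}^2\le C\sum_{\nu,\gamma}\frac{|U_\nu|^2}{|a+\gamma|^2|b+\bar\gamma+\bar\nu|^2}\le C.$$
Comparison of the sum $\vartheta$ with an integral gives
$$\vartheta(a,b)=\frac1{ab}-2\log(1+|b|)+O(1).$$
Now (ii) follows from $|\det_2(1+B)|\le e^{\|B\|_{HS}^2/2}$ and the rapid decay of $U_\nu$. For fixed $a\notin\Gamma$ we have $\|B\|_{HS}\to0$ as $b\to\infty$ away from the lattice. Hence $F\not\equiv0$. ///

**Proposition 3.2.** *If $U$ belongs to an immersed torus, then $F$ vanishes at the spin point to order at least four. Its quartic term is a constant times the square of a quadratic form that is real on real points.*

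**Proof:** Displace the spin point by $(k,\bar k)$. The operator stays self-adjoint. Its Schur complement $H(k)$ on the kernel $\mathcal K$ at $k=0$ is Hermitian and satisfies $jH(k)j^{-1}=H(-k)$. By (3.1), the linear part $H_1$ vanishes as a form on $\operatorname{span}(\psi,j\psi)$. The dimension of $\mathcal K$ is even.

- If $\dim\mathcal K=2$, then $H_1=0$. The quadratic part is Hermitian and commutes with $j$, so it is a real scalar.
- If $\dim\mathcal K=4$, then $H_1=\begin{pmatrix}0&A\\A^*&*\end{pmatrix}$, where $A$ anticommutes with $j$. So $\det A$ is real and $\det H_1=(\det A)^2$.
- If $\dim\mathcal K\ge6$, the quartic term vanishes.

Replacing $k$ by $ik$ in the complexification passes to real points and only changes the sign of a quadratic form. ///

## 4 The trivial spin structure

With $\lambda=b-\zeta(a)$ we put
$$\varphi=\lambda^3-3\wp(a)\lambda+\wp'(a),\qquad P=\sigma(a)\varphi,\qquad Q(a,b)=\overline{P(\bar b,\bar a)}=:\bar\sigma(b)\varphi^*.$$
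The function $\varphi$ is odd and well defined on $X$, and $\varphi^*=-\bar\varphi$ at real points. The function $P$ is entire and even, with
$$P=-3(b+\beta a)^2+\tfrac14g_2a^2+\text{terms of order}\ge4.\tag{4.1}$$

Let $C=\{P=0\}\subset X$, and assume that $\Gamma$ is close to the hexagonal lattice. The discriminant of $\varphi$ in $\lambda$ is $27(g_2\wp+g_3)$. Thus $C$ covers the $a$-torus three times, and its normalization has genus at most two. It has two branches through the origin and no other singularity. It has one end, on which $a\to0$ and $ab\to3$.

In the hexagonal case let $u_j=\ell e^{i\pi(j-1)/3}$ generate $\Gamma$, where $\ell^2=2\pi/\sqrt3$. Put $e_1=\wp(u_1/2)$. Then $C$ is parametrized by
$$b=3\zeta_{\Gamma'}(a),\qquad a\in\mathbb C/\Gamma',\qquad\Gamma'=i\sqrt3\,\Gamma.\tag{4.2}$$
Indeed, the slope $S=db/da$ satisfies $S'^2=\frac43(e_1^3-S^3)$. The addition theorem gives $\lambda=-S'/S$ and $\wp=-S/3+4e_1^3/(3S^2)$. Hence $\varphi=0$ and $\varphi_b=-3S$. The two zeros of $S$ lie over the origin.

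**Lemma 4.1.** *Apart from the origin, all zeros of $Q$ on $C$ are real and simple, and they satisfy $|\varphi_a|>|\varphi_b|$.*

**Proof:** First let $\Gamma$ be hexagonal, and put $y=b+\bar a$. The real points of $C$ are the zeros of $\bar\sigma(y)$, and they are zeros of $Q$. We compare the number of zeros of $Q$ with the sum of the indices of $\bar\sigma(y)$.

By the quasi-periods, the boundary of a period cell of $\Gamma'$ contributes $-3$ to the first count and $-12$ to the second. Surround the end by a contour on which $b$ is large and stays away from the lattice. There $\varphi^*\sim-\bar b^3$ and $y-b\to0$, so the winding numbers differ by $-3$. The first count therefore exceeds the second by $6$.

At each of the two points over the origin, $Q$ has a double zero and the index is $-1$. This uses up the whole excess.

The Jacobian of $y$ is $|S|^2-1$, and at a real point $dQ/da$ vanishes exactly when $|S|=1$. In that case $Dy$ has rank one, so the index is at most $1$. Thus any nonreal zero, and any real zero with $|S|\le1$, would give a positive excess. This proves the claim.

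Now perturb $\Gamma$. In a small ball about the origin, $P$ and $Q$ keep intersection number four, and by (4.1) all of it lies at the origin. Outside the ball the excess is a relative degree, determined by the boundary circles and by the behaviour $\bar b^3$ at the end. It remains zero. ///

We call these zeros *nodes*. On the normalization of $C$ consider
$$\omega=\frac{F\,da}{P_b\,Q}=-\frac{\Phi\,da}{\varphi_b\,\varphi^*}.$$
Its poles lie at the nodes and over the origin. At a node,
$$\operatorname{Res}\omega=\frac{\Phi}{|\varphi_a|^2-|\varphi_b|^2}\ge0.\tag{4.3}$$
On a contour as above with $|b|\approx R$, we have $|\varphi_b|\approx R^2$ and $|\varphi^*|\approx R^3$. So
$$|\omega/da|\le CR^{2w-5},\tag{4.4}$$
while the contour has length $O(1/R)$ in the variable $a$.

Consequently, **for $w<3$ the residues of $\omega$ sum to zero.** In the hexagonal case the same holds for $S^{-j}\omega$ with $j\ge0$.

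**Proposition 4.2.** *If $T$ is hexagonal or sufficiently close to hexagonal, then every conformal immersion with trivial spin structure has $\mathcal W>12\pi$.*

**Proof:** Suppose $w\le3$. On each branch through the origin, $P_bQ$ vanishes to order at most four. By Proposition 3.2, $\omega$ has no pole there. Apply the residue formula to $\tau U$ and let $\tau\nearrow1$. By (4.3), all residues of $\omega$ vanish.

By (4.4) and the maximum principle, $\omega$ has at most a simple pole at the end. So it is holomorphic on the compactified normalization. It is invariant under $(a,b)\mapsto(-a,-b)$, and therefore vanishes at the fixed points. These include the end and the three nonzero spin points. As the genus is at most two, $\omega=0$.

Thus $F$ vanishes on $C$. By Proposition 3.1 (i) and evenness, it also vanishes on $\{Q=0\}$. So $F=hPQ$ with $h$ holomorphic on $X$. For large $\xi$, with $a$ and $\bar b$ away from the lattice, we have $|h|\le C|\xi|^{2w-6}$. By the maximum principle on polydiscs, $h$ is bounded and hence constant. As $F\not\equiv0$, it follows that $w=3$.

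The quadratic parts of $P$ and $Q$ are coprime, and by Proposition 3.2 their product is a square. So the quadratic form in (4.1) is a square, that is, $g_2=0$.

It remains to exclude $w=3$ on the hexagonal torus. We have just shown that all nearby immersions have energy at least $12\pi$, whatever their conformal class. Hence $f$ is a Willmore torus. Its spectral curve $\{PQ=0\}$ is reducible. By Bohle and Taimanov [BT], a Willmore torus with reducible spectral curve is a Möbius image of a minimal torus with planar ends. The energy $12\pi$ requires three ends. By Kusner and Schmitt [KuS], there is no minimal torus with three embedded planar ends. ///

## 5 The nontrivial spin structures

**Proposition 5.1.** *Every conformal immersion of the hexagonal torus with nontrivial spin structure has $\mathcal W>12\pi$.*

**Proof:** Suppose $w\le3$. After a rotation, the spin point is $(u_1/2,\bar u_1/2)$.

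*Step 1: Expansion.* The characters $Z^\kappa=e^{\bar\kappa a-\kappa b}$, $\kappa\in\Gamma$, identify $X$ with $(\mathbb C^*)^2$ and the real points with $(\mathbb R^*)^2$. The function $E=e^{-ab}F$ is well defined on $X$. We write
$$E=\sum_\kappa\epsilon(\kappa)d_\kappa Z^\kappa,\qquad d_\kappa=d_{-\kappa}\in\mathbb R.$$
By Proposition 3.1 (i) and the quasi-periodicity of $\sigma$,
$$E\ge0\text{ on the positive quadrant},\qquad E\le0\text{ on the other three}.\tag{5.1}$$
By Proposition 3.1 (ii) and the maximum principle, $|E|\le C(1+|\xi|)^{2w}e^{|\xi|^2/2}$. Cauchy's estimate on the torus $\xi=\kappa$ gives
$$|d_\kappa|\le C(1+|\kappa|)^{2w}e^{-|\kappa|^2/2}.\tag{5.2}$$

For $U=0$, the coefficients $d_\kappa$ are proportional to $e^{-|\kappa|^2/2}$. Since $P=(b-\partial_a)^3\sigma(a)$, those of $e^{-ab}PQ$ are proportional to
$$d^*_\kappa=\text{const}\cdot(|\kappa|^6-9|\kappa|^4+18|\kappa|^2-6)\,e^{-|\kappa|^2/2}.$$
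With $N=|\kappa|^2/\ell^2$, we normalize as follows.

| $N$ | 0 | 1 | 3 | 4 | 7 | 9 | 12 | 13 | 16 |
|---|---|---|---|---|---|---|---|---|---|
| $d^*$ | −177.8 | −55.09 | 53.02 | 29.64 | 1 | 0.0622 | 6.92·10⁻⁴ | 1.46·10⁻⁴ | 1.23·10⁻⁶ |

Put $\langle\kappa\rangle=Z^\kappa+Z^{-\kappa}$ and
$$s_1=\langle u_1\rangle-2,\qquad s_2=\langle u_2\rangle+2,\qquad s_3=\langle u_3\rangle+2.$$
These vanish to second order at the spin point, with linearly independent quadratic parts. They satisfy
$$s_1s_2s_3=\Delta(s):=s_1^2+2s_1(s_2+s_3)+(s_2-s_3)^2.$$
The rule $\langle\kappa\rangle\langle\nu\rangle=\langle\kappa+\nu\rangle+\langle\kappa-\nu\rangle$ converts the series for $E$ into a series in monomials that involve at most two of the $s_i$. If $\kappa=mu_i\pm nu_j$ lies between the adjacent vectors $u_i$ and $\pm u_j$, the leading monomial of $\langle\kappa\rangle$ is $s_i^ms_j^n$.

By Proposition 3.2 and (5.1), there are $q\in\mathbb R^3$ and $\mu\in\mathbb R$ with
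$$-E=(q\cdot s)^2+\mu\Delta(s)-\sum_{i\ne j}h_{ij}s_i^2s_j-\sum_in_is_i^3+R,\tag{5.3}$$
where $R$ contains the monomials of degree at least four. We write
$$q=(r,\alpha-t,\alpha+t),\qquad\Pi=\max q_i^2,\qquad K=0.056(\Pi+|\mu|).$$
Changing the sign of $q$ and exchanging the indices $2,3$, we may assume $r,t\ge0$.

*Step 2: Coefficient bounds.* Let $K'$ be the least number for which the hypotheses of Lemma A.1 hold. The lemma bounds $h_{ij}$, $n_i$ and $R$ in terms of $K'$. Expanding (5.3) then gives, for $N=0,1,3,4$ respectively,
$$|d_\kappa|\le(42,\,14,\,2,\,1)\,(\Pi+|\mu|)+(78,\,38,\,10.1,\,4.5)\,K'.$$
One of the hypotheses is an equality, and in each case it follows that $K'\le K$. Therefore
$$|h_{ij}|\le1.004K,\qquad-0.015K\le n_i\le0.063K.\tag{5.4}$$
The coefficients of $s_i^2s_j^2$, $s_i^3s_j$ and $s_i^4$ in $R$ are bounded by
$$6.93\cdot10^{-4}K,\qquad1.47\cdot10^{-4}K,\qquad1.3\cdot10^{-6}K.\tag{5.5}$$
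The remaining coefficients are below $10^{-8}K$ and decay like $d^*$. Together they contribute less than $10^{-4}K$ to each inequality below.

*Step 3: Pointwise inequalities.* Let $s\in\mathbb R^3$ have nonzero entries and $\Delta(s)>0$. Scale it so that $s_1s_2s_3=\Delta(s)$. Then $|\langle u_i\rangle|\ge2$ for all $i$, so $s$ comes from a real point. This point lies in the positive quadrant exactly when all $s_i$ have the same sign.

Dividing (5.1) by $\Delta(s)$, we obtain the inequality
$$[s]:\qquad\pm\Big(\frac{(q\cdot s)^2}{\Delta(s)}+\mu-\sum h_{ij}\frac{s_i}{s_k}-\sum n_i\frac{s_i^2}{s_js_k}\Big)\le\varrho(s)K.$$
Here $\{i,j,k\}=\{1,2,3\}$, and the plus sign is taken when all $s_i$ have the same sign. The left side is invariant under scaling of $s$. The number $\varrho(s)$ bounds $|R|/(K\Delta)$ at the scaled point. From (5.5) we get:

| $s$ | $\varrho(s)$ | $s$ | $\varrho(s)$ |
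|---|---|---|---|
| (1,6,1), (1,1,6) | 0.132 | (4,1,−1) | 0.055 |
| (4,1,1) | 0.088 | (2,1,−1) | 0.020 |
| (5,1,5) | 0.112 | (4,3,−3) | 0.015 |
| (2,1,6) | 0.093 | (−24,1,9) | 0.193 |
| (6,1,2) | 0.119 | | |

The origin, where $s=(0,4,4)$, gives in the same way
$$[0,1,1]:\qquad\alpha^2-h_{23}-h_{32}-n_2-n_3\le0.005K.$$

*Step 4: Residue inequalities.* Appendix B constructs a linear functional that is nonnegative on $E$. Applying it and its images under the symmetries of $\Gamma$ to (5.3) gives six inequalities
$$I_{ij}:\qquad(\text{linear form in }h,n)\le J_{ij}+0.019K.$$
The coefficients on the left are:

| | $h_{12}$ | $h_{13}$ | $h_{21}$ | $h_{23}$ | $h_{31}$ | $h_{32}$ | $n_1$ | $n_2$ | $n_3$ |
|---|---|---|---|---|---|---|---|---|---|
| $I_{12}$ | 1.0319 | .0358 | −.0355 | .0037 | .0021 | .0056 | 3.068 | −1.408 | .535 |
| $I_{21}$ | .0221 | .0106 | .9425 | .0245 | −.0157 | .0234 | −1.498 | 3.254 | .535 |
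| $I_{23}$ | .0346 | .0125 | −.0371 | 1.0041 | −.0262 | −.0056 | .471 | 3.254 | −1.408 |

The coefficients on the right are:

| | $r^2$ | $t^2$ | $\alpha^2$ | $rt$ | $r\alpha$ | $t\alpha$ | $\mu$ |
|---|---|---|---|---|---|---|---|
| $10^3J_{12}$ | 15.50 | 14.54 | 11.07 | 4.10 | −9.75 | −4.30 | 20.29 |
| $10^3J_{21}$ | 7.50 | 23.57 | 17.87 | 5.14 | −8.56 | −20.14 | 22.52 |
| $10^3J_{23}$ | 5.35 | 29.83 | 15.92 | 1.04 | −4.46 | −15.84 | 30.73 |

The inequalities $I_{13},I_{31},I_{32}$ arise by exchanging the indices $2,3$ and replacing $t$ by $-t$. The term $0.019K$ includes both $R$ and the rounding of these tables.

*Step 5: Combination.* We form four nonnegative combinations.

| | pointwise part | weights of $I_{12},I_{13},I_{21},I_{23},I_{31},I_{32}$ |
|---|---|---|
| 0 | .3[1,6,1] + .3[1,1,6] + .4[4,1,1] + .6[0,1,1] | 1.63, 1.63, 2.67, 2.66, 2.67, 2.66 |
| I | .52[1,6,1] + .48[1,1,6] + .51[4,1,−1] + .1[−24,1,9] | 2.52, 0.55, 4.29, 3.29, 3.04, 3.38 |
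| II | .48[1,6,1] + .22[5,1,5] + .3[2,1,6] + .71[2,1,−1] | 1.91, 0.06, 4.20, 2.51, 4.12, 1.75 |
| III | [6,1,2] + 2.5[0,1,1] + .62[4,3,−3] | 3.37, 4.68, 1.53, 2.06, 3.16, 3.15 |

In each sum the coefficients of the $h_{ij}$ cancel, up to a total of less than $0.02$. The $n_i$ remain on the right with coefficients
$$(2.0,-2.1,-2.1),\quad(0.35,0.65,-1.55),\quad(8.63,-1.25,-12.53),\quad(-1.02,-3.65,-10.96).$$
We estimate them by (5.4), add all error terms, and multiply by $10^3$. This gives
$$G(r,t,\alpha)+m\mu\le\varepsilon(\Pi+|\mu|)\tag{5.6}$$
with the following quadratic forms $G$ and constants.

| | $r^2$ | $t^2$ | $\alpha^2$ | $rt$ | $r\alpha$ | $t\alpha$ | $m$ | $\varepsilon$ |
|---|---|---|---|---|---|---|---|---|
| 0 | 96.0 | 43.0 | 1168.8 | 0 | 511.2 | 0 | 650.1 | 34 |
| I | −881.2 | 66.6 | 891.3 | 623.6 | 772.4 | −137.8 | −42.3 | 35 |
| II | −383.2 | −240.4 | 686.0 | 773.6 | 555.5 | −345.4 | −68.2 | 67 |
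| III | 114.6 | −798.5 | 2367.4 | 751.6 | 635.0 | 26.5 | −49.1 | 42 |

These forms satisfy
$$\begin{aligned}G_0&\ge39\,\Pi&&\text{everywhere},\\G_{\rm I}&\ge45\,\Pi&&\text{for }0\le r\le0.625\,t,\\G_{\rm II}&\ge75\,\Pi&&\text{for }0.625\,t\le r\le1.08\,t,\\G_{\rm III}&\ge50\,\Pi&&\text{for }r\ge1.08\,t\ge0.\end{aligned}$$
To check this, replace $\Pi$ in turn by $r^2$ and by $(t\pm\alpha)^2$, and minimize the difference over $\alpha$. In row 0 the results are positive definite. In rows I and II they are concave in $r/t$, and for $t=1$ they exceed $6$ at both endpoints. In row III they increase with $r$, and they exceed $25$ at $(r,t)=(1.08,1)$.

Row 0 of (5.6) now forces $\mu\le0$. In the other rows $-m>\varepsilon$, so the row belonging to the sector of $(r,t)$ forces $\Pi=\mu=0$. Then $K=0$, and Lemma A.1 gives $E\equiv0$. This contradicts Proposition 3.1. ///

## 6 The optimal bound

**Lemma 6.1.** *Let $T$ be sufficiently close to the hexagonal torus. Let $f$ be a limit as in Proposition 2.1 that has a branch point and satisfies $\mathcal W(f)\le12\pi$. Then $T$ is hexagonal and the spin structure is trivial.*

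**Proof:** Invert at the branch point, which we place at $z=0$. Since all multiplicities are odd, the resulting minimal surface has Weierstrass spinors $v_1,v_2$. They are holomorphic except for poles of order at most two at $0$. Along each period $\gamma$ they satisfy
$$\int v_1^2=\overline{\int v_2^2},\qquad\operatorname{Re}\int v_1v_2=0.$$
After a similarity, $v_2$ has at most a simple pole and $v_1$ has a prescribed leading coefficient. We use $\int_\gamma\wp=-\bar\gamma-\beta\gamma$ and $\int_\gamma\wp^2=g_2\gamma/12$.

For the trivial spin structure, $v_1=\wp+c_1$ and $v_2=c_2$. The conditions read
$$c_1^2-2\beta c_1+\frac{g_2}{12}=0,\qquad\bar c_2^2=-2c_1,\qquad\operatorname{Re}\,c_2\big((c_1-\beta)\gamma-\bar\gamma\big)=0.$$
The first makes $c_1$ small. Then the third gives $c_2=0$. Hence $c_1=0$ and $g_2=0$.

For a nontrivial spin structure, $v_1=v'+c_1v$ and $v_2=c_2v$ with $v=\sqrt{\wp-e_1}$. On the hexagonal torus $e_1>1$, and the first condition is a regular linear system with solution
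$$c_1^2=\frac{e_1(e_1^2+1)}{e_1^2-1},\qquad\bar c_2^2=\frac{2e_1^2}{e_1^2-1}.$$
The second condition requires $c_1c_2=0$. This contradiction persists for nearby lattices. ///

**Theorem 6.2.** *The statements (a)–(d) of the introduction hold.*

**Proof:** (a) Apply Proposition 2.1 to a minimizing sequence. The limit has energy below $12\pi$. So it is unbranched, minimizing and smooth.

(b) Combine Propositions 2.2, 4.2 and 5.1.

(c) Suppose that non-hexagonal tori $T_m$ tend to the hexagonal one and satisfy $\mathcal M(T_m)\le12\pi$. By Proposition 2.1 and Lemma 6.1, they have smooth minimizers $f_m$. By Proposition 4.2, the spin structures are nontrivial. Let $f$ be a limit of the $f_m$. It is unbranched by Lemma 6.1. As $\mathcal W(f)\le12\pi$, it is a smooth minimizer on the hexagonal torus. This contradicts (b).

(d) Choose $p+2$ points on $S^2$ that are $C\delta$-dense and $\delta$-separated, where $\delta\approx p^{-1/2}$. Let $\phi:\Sigma\to S^2$ be a cyclic triple cover branched at these points. It has genus $p$, and $\mathcal M(\Sigma)\le12\pi$ by Proposition 2.2.

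Give $\Sigma$ the pull-back metric, of area $12\pi$. Let $u$ transform by a nontrivial character of the deck group. On the disc of radius $\delta/2$ about each branch value, the angular derivative gives $\int|u|^2\le C\delta^2\int|\nabla u|^2$. Poincaré's inequality for $|u|$ on discs of radius $C\delta$ extends this estimate to all of $\Sigma$. For large $p$ the first eigenvalue is therefore $2$, and its eigenfunctions factor through $\phi$.

Following [LY], regard a conformal immersion $f$ as a map to $S^3$, and move its centre of mass for this metric to zero by a Möbius transformation. Then
$$24\pi\le\int|\nabla f|^2=2\operatorname{Area}(f)\le2\mathcal W(f).$$
Equality would make $f$ factor through $\phi$, which is impossible for an immersion. ///

# Appendix

## A A maximum principle

We use the notation of §5.

**Lemma A.1.** *Let $w\le3$. Suppose that $1.15|d_\kappa|$ is at most $1000K$, $400K$, $Kd^*_\kappa$, $Kd^*_\kappa$ for $N=0,1,3,4$, respectively. Then $|d_\kappa|\le Kd^*_\kappa$ for $N\ge7$, and $d_\kappa\ge-0.227Kd^*_\kappa$ for $N=9$.*

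**Proof:** Passing to the limit in $\tau U$ and scaling, we may assume $w<3$ and $K=1.15$. Then $\phi=d/d^*$ tends to zero at infinity by (5.2). We have $|\phi|\le1$ for $N=3,4$. At the points with $N\le1$, which we call *central*, $|\phi|\le7.3$.

Write $d^*=\text{const}\cdot L(N)e^{-|\kappa|^2/2}$ with $L$ a monic cubic. Its roots are $0.115$, $0.632$ and $1.734$, so $\log L$ is concave for $N\ge3$. Put $\lambda_N=L'(N)/L(N)$.

*Weights.* For $N(\kappa)\ge7$, the equation
$$3\zeta_{\Gamma'}(a)+\bar a=\bar\kappa\tag{A.1}$$
has a solution with $|a|\le0.7$, by the contraction principle. Here we use $|3\zeta_{\Gamma'}(a)-3/a|\le0.014|a|^5$. The solution is a node.

For $\kappa=2u_1+u_2$ it is $a=0.68958\,e^{0.33386i}$, and for $\kappa=3u_1$ it is $a=0.58503$. For $N\ge12$, it lies within $10^{-4}$ of $\rho\kappa/|\kappa|$, where $\rho$ is the small root of $\rho+3/\rho=|\kappa|$. Both $\rho|\kappa|/3$ and $N\lambda_N/3$ lie between $1+x$ and $1+x+2.5x^2$, where $x=3/|\kappa|^2$. In all cases
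$$|\ell a-\lambda_N\kappa/\ell|\le0.012.$$

At this node, (5.1) reads
$$\phi_\kappa\le\sum_{\nu\ne0}\epsilon(\nu)p_\nu\phi_{\kappa+\nu},\qquad p_\nu=e^{-|\nu|^2/2-2\operatorname{Re}(\bar a\nu)}\frac{L(N(\kappa+\nu))}{L(N(\kappa))}.\tag{A.2}$$
Equality holds for $\phi\equiv1$, since $PQ$ vanishes there. If $\kappa+\nu$ is not central, concavity gives
$$0<p_\nu\le\exp\Big(-(\pi/\sqrt3-\lambda_N)N(\nu)+0.024\sqrt{N(\nu)}\Big).\tag{A.3}$$

Let $u$ run through the six shortest lattice vectors. For $N\ge12$ we have $\lambda_N\le0.27$, and in a step $u$ the function $\log L$ falls below its tangent by at most $0.7$. Hence
$$p_u-20p_{2u}\ge0.079e^{\lambda_N}-0.0149e^{4\lambda_N}\ge0.059.$$

For $N=7,9$ we list lower bounds for $p_u$ and upper bounds for $p_{2u}$. A dash means that $\kappa+2u$ is central.

- $N=7$: $(.105,.0002)$, $(.073,-)$, $(.134,.0004)$, $(.152,.0015)^\dagger$, $(.267,.0045)$, $(.232,.0021)$.
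- $N=9$: $(.113,.0003)$, $(.083,-)^\dagger$, twice $(.177,.0009)$, twice $(.212,.0029)$.

The marked steps lead to $N=4$. The sum of $|p_\nu|$ over central points is at most $0.00051$ for $N=7$ and $0.00003$ for $N=9$.

*Lower bound.* Consider the four real points that have the same moduli $|Z^\nu|$ as the node. Adding (5.1) at two of them gives
$$\sum_{\nu\in\mathbb Zu+2\Gamma}p_\nu\phi_{\kappa+\nu}\ge0.$$
Let $M=\sup_{N\ge3}|\phi|$. By (A.3), we obtain $\phi_\kappa\ge-0.63\max(M,1)$ for $N\ge7$. For $\kappa=3u_1$ and $u=u_1$, the explicit weights give $\phi_\kappa\ge-0.227\max(M,1.15)$.

*Upper bound.* Suppose $M>1.15$. By the lower bound, $\phi(\kappa_0)=M$ at some point with $N\ge7$. For $M'>M$ put $\psi=M'-\phi$ at noncentral points and $\psi=M'$ at central points. Let
$$H(M')=\sup_{\kappa,u}\frac{\psi_{\kappa+u}}{\psi_\kappa}.$$
This is continuous in $M'$ and tends to $1$ as $M'\to\infty$. We claim that $H\le20$ implies $H\le19.5$.

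For steps starting at $N\le4$, the quotient is at most $2M'/(M'-1)<16$.

For $N(\kappa)\ge7$, apply (A.2) to $M'-\phi$. We estimate the terms of unfavourable sign as follows, with $\|\nu\|$ the number of lattice steps in $\nu$.

- For $\nu=2u$, we use $\psi_{\kappa+2u}\le20\psi_{\kappa+u}$.
- For the longer $\nu\in2\Gamma$, we use $\psi_{\kappa+\nu}\le20^{\|\nu\|}\psi_\kappa$. By (A.3) these terms total at most $0.14\psi_\kappa$, and at most $0.01\psi_\kappa$ if $N\ge12$.
- At central points, $|M'-\phi|\le57(M'-1)$, while $M'-1\le\psi$ at $N=3,4$. For $N=7,9$ these terms are absorbed by the marked step.
- For $N\ge12$, the central terms have $N(\nu)\ge7$ and $|p_\nu|\le1.8\cdot10^{-4}\exp\big(-\pi N(\nu)/\sqrt3+1.88\sqrt{N(\nu)}\big)$. As $M'-1\le20^{\|\nu\|-1}\psi_\kappa$, they total at most $0.03\psi_\kappa$.

Dropping the remaining nonnegative terms gives
$$0.059\sum_u\psi_{\kappa+u}\le1.15\,\psi_\kappa,$$
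which proves the claim.

Hence $H\le20$ for all $M'>M$. As $M'\searrow M$ we have $\psi_{\kappa_0}\to0$, so $\psi\to0$ at every point. But $\psi\ge0.15$ at $N=4$. This contradiction shows $M\le1.15$. ///

## B Residues

Let $\Gamma$ be hexagonal. Then
$$\ell=1.9046256,\qquad e_1=1.6259637,\qquad g_3=4e_1^3,\qquad k^2:=g_3/3=5.731540.$$
By (4.3), the residue of $\omega$ at a node is $\Phi/\big(9|S|^2(|S|^2-1)\big)$. We single out nine *inner* nodes.

- At the three points $(u_i/2,\bar u_i/2)$, we have $S=e_1\bar u_i^2/\ell^2$, and the residue is $-0.072006\,E$.
- For $\kappa=\pm2u_i$, equation (A.1) has a solution with $|a|=1.130580$. There $S=-2.235957\,\bar u_i^2/\ell^2$ and $Z^\nu=\exp(\pm1.548091\operatorname{Re}(\bar\nu u_i)/\ell)$. The residue is $0.00513947\,E$.

At a point over the origin, with local coordinate $a$, we have
$$b=\frac k2a^2-\frac{k^2}{30}a^5+\dots,\qquad S=ka\Big(1-\frac k6a^3+\dots\Big),\qquad\omega=\frac{E\,da}{9ka^4}\Big(1+\frac{5k}6a^3+\dots\Big).$$
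The omitted terms in the brackets are real multiples of powers of $a^3$.

Let $\Lambda_j(E)$ be minus the sum of the residues of $S^{-j}\omega$ over the origin and at the inner nodes. On $\frac12\langle\kappa\rangle$, the contribution of the origin is
$$\frac{|\kappa|^2}9-\frac5{27},\qquad-\frac{\bar\kappa^4}{108k^2}-\frac{\kappa^2}{36},\qquad\frac{\bar\kappa^2(|\kappa|^2-7)}{54k^2}\qquad\text{for }j=0,1,2.$$
For $j=3$ its imaginary part is $\operatorname{Im}\kappa^6/(3240k^4)$. This yields the following values on $\frac12\langle\kappa\rangle$.

| $\kappa$ | $\Lambda_0$ | $\Lambda_1$ | $\Lambda_2$ | $\operatorname{Im}\Lambda_3$ |
|---|---|---|---|---|
| $0$ | −0.000004 | 0 | 0 | 0 |
| $u_1$ | 0.000305 | −0.000049 | 0.000005 | 0 |
| $u_2+u_3$ | 0.08507 | 0.01257 | 0.00157 | 0 |
| $2u_1$ | −0.42416 | 0.04943 | −0.00239 | 0 |
| $2u_1+u_2$ | −7.5005 | 2.3876 + 1.3683i | −0.28636 − 0.66073i | 0.13983 |
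| $3u_1$ | −33.174 | 13.229 | −4.2925 | 0 |
| $2u_2+2u_3$ | −66.52 | −17.81 | 2.00 | 0 |
| $3u_1+u_2$ | −159.16 | 64.63 + 5.40i | −24.97 − 1.41i | 0.979 |
| $4u_1$ | −678.1 | 296.6 | −126.2 | 0 |

Rotating $\kappa$ by $\pi/3$ multiplies $\Lambda_j$ by $e^{2\pi ij/3}$, and conjugating $\kappa$ conjugates $\Lambda_j$. As a check, these functionals annihilate $e^{-ab}PQ$.

For $w<3$, the residue formula shows that $\Lambda_j(E)$ is the sum of the residues of $S^{-j}\omega$ at the remaining nodes. All of these satisfy $|S|>6$. Indeed, the formula for $U=0$ reads
$$\sum_{\text{nodes}}\frac1{|S|^2(|S|^2-1)}=1.$$
The inner nodes contribute $0.9904$. The twelve nodes with $N=7$ have $6.3<|S|<6.33$ and contribute more than $0.0076$. The others come in orbits of six under rotation, so they have $|S|>7$.

Now put
$$g(S)=1+\frac{-5+2i}S+\frac{10-18i}{S^2}+\frac{54i}{S^3}.$$
For $1/S=-e^{i(x+\pi/6)}/6$ we have
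$$\operatorname{Re}g\ge0.86+0.888\cos x+0.572\cos2x+0.25\cos3x>0.$$
So $\operatorname{Re}g>0$ for $|S|\ge6$. By (4.3),
$$\mathcal F(E):=\frac1{90}\operatorname{Re}\big(\Lambda_0+(-5+2i)\Lambda_1+(10-18i)\Lambda_2+54i\Lambda_3\big)(E)\ge0.$$
Continuity in $\tau U$ extends this to $w=3$. The same holds for the images of $\mathcal F$ under the symmetries of $\Gamma$, which permute the three pairs $\pm u_i$.

We expand the monomials in (5.3) by the product rule for $\langle\kappa\rangle$ and insert the table. Then $\mathcal F$ gives $I_{12}$, and the permuted functionals give the other $I_{ij}$.

On the three families of monomials $s_i^2s_j^2$, $s_i^3s_j$, $s_i^4$, the absolute values of the functional sum to at most $(10.6,\,66.1,\,200)$ for $I_{12}$ and $I_{23}$. For $I_{21}$ they sum to at most $(5,\,71,\,200)$. By (5.5), the remainder $R$ contributes less than $0.0175K$. Rounding the tables in Step 4 adds less than $0.0015K$. This gives the error term $0.019K$ used there.
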